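# 4-DIMENSIONAL BORDISM AND THE RELATIONS AMONG KIRBY MOVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every diffeomorphism between 3-manifolds presented by framed links is induced by a sequence of Kirby moves. We prove that two such sequences induce isotopic diffeomorphisms exactly when they are related by five explicit types of relation: isotopy, commutation, pentagon, absorption, and tetrahedron. We deduce a presentation of the oriented 4-dimensional bordism category of connected 3-manifolds by framed links in $S^3$, with finitely many types of generator and relation.

**Contents**

1. Introduction
2. The Kirby presentation
3. The surgery space
4. Loops and spheres of surgeries
5. Coherence
6. From surgeries to framed links
7. From bordisms to movies

Appendix A. Low-degree homotopy of Madsen–Tillmann spectra

## 1. Introduction

Bartlett, Douglas, Schommer-Pries and Vicary [2] reduce a Cerf-theoretic presentation of extended 3-dimensional bordism to a short list of relations, and they compare this reduction with Kirby's calculus of framed links. One dimension higher, the framed links themselves should be the objects of a presentation. Kirby's theorem is not enough for this. A 4-dimensional field theory assigns a vector space to a 3-manifold, so one must know when two sequences of Kirby moves induce the same diffeomorphism. This paper answers that question.

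Let $M$ be a compact connected oriented 3-manifold, possibly with boundary. We form a groupoid $\mathbf{Kir}(M)$ as follows:

- objects are framed links in $M$;
- morphisms are generated by isotopies, blow-downs, handle slides, and cancellations of a component against a 0-framed meridian;
- relations are the five types listed in Definition 5.

Write $\mathbf{Man}(\partial M)$ for the groupoid of compact connected oriented 3-manifolds with boundary $\partial M$ and isotopy classes of diffeomorphisms relative to the boundary.

**Theorem 1.** *Surgery defines an equivalence of groupoids $\mathbf{Kir}(M)\simeq\mathbf{Man}(\partial M)$.*

Essential surjectivity is the Lickorish–Wallace theorem. Fullness is Kirby's theorem [14], as extended by Fenn and Rourke [6] and Roberts [20]. The new assertion is faithfulness: the list of relations is complete.

Let $\mathbf{Bord}^{\mathrm{conn}}_{34}$ be the category of closed connected oriented 3-manifolds and diffeomorphism classes of connected oriented smooth bordisms. In Definition 8 we add three handle moves and three types of relation to $\mathbf{Kir}(S^3)$, obtaining a category $\mathbf{Mov}$ of movies of framed links.

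**Theorem 2.** *There is an equivalence of categories $\mathbf{Mov}\simeq\mathbf{Bord}^{\mathrm{conn}}_{34}$.*

**Corollary 3.** *Up to isomorphism, a functor out of $\mathbf{Bord}^{\mathrm{conn}}_{34}$ is the same as an assignment of objects to framed links in $S^3$, and of morphisms to moves, which respects Definitions 5 and 8. Closed connected oriented smooth 4-manifolds are classified by movies from the empty link to itself, modulo these relations.*

Juhász [12] presented bordism categories using all manifolds and all diffeomorphisms as generators. Theorem 2 uses his result and eliminates those generators in dimension 4. The analogues of Theorem 1 for link diagrams and Heegaard diagrams are due to Carter and Saito [3] and to Juhász, Thurston and Zemke [13]. Our relations between slides are the geometric Steinberg relations of Hatcher and Wagoner [11]; a category of slides also appears in work of Habiro [10]. For the present state of the 3-dimensional programme of [2], see Lim [15].

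The proof uses a space whose points are 3-manifolds and whose paths are surgeries. Its fundamental group accounts for the Kirby moves, and its second homotopy group for the relations among them. The idea of such a space comes from Madsen and Weiss [17], and Perlmutter [19, Theorem B with $d=3$, $k=1$] determined the homotopy type of a Morse-theoretic version. Proposition 9 is a form of that result, which we reprove in the model we need. We then show that the second homotopy group is $(\mathbb Z/2)^4$, generated by four movies in a ball, and that this implies Theorem 1.

**1.1. Outline.** Section 2 defines the presentations. In Section 3 we construct the surgery space, and in Section 4 we compute its first two homotopy groups. In Section 5 we deduce a coherence theorem for a 2-category of surgeries. Section 6 translates this into framed links and proves Theorem 1, and Section 7 proves Theorem 2. Appendix A records some homotopy groups of spectra.

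## 2. The Kirby presentation

In this section we define $\mathbf{Kir}(M)$ and $\mathbf{Mov}$.

Manifolds are smooth, compact and oriented, and connected manifolds are nonempty. Diffeomorphisms preserve orientation and fix the boundary. Framed links lie in the interior and are unordered and unoriented.

Surgery on $L\subset M$ gives a manifold $M_L$ with a dual link $L^*$. We identify $M\setminus L$ with $M_L\setminus L^*$, using the following formula in the tubes:
$$(z,rw)\longmapsto(rz,w),\qquad z,w\in S^1,\quad 0<r<1. \tag{1}$$
Tubular neighbourhoods are a contractible choice, and we shrink them without comment. We use two classical facts throughout.

- **(LW)** Two connected 3-manifolds with the same boundary differ by surgery on a framed link; see [20].
- **(C)** Every diffeomorphism of a 3-ball is isotopic to the identity [4]. The same holds for a solid torus, by cutting along a meridian disc.

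**Definition 4.** The *Kirby moves* on a framed link $L\subset M$ are as follows. All discs are unoriented.

- An *isotopy* is a path of framed links.
- A *blow-down* deletes a $\pm1$-framed component bounding a disc $D$ whose interior misses $L$. Its *support* is $D$.
- A *cancellation* deletes two components $K$ and $\mu$. Here $\mu$ is 0-framed and bounds a disc $D$ whose interior meets $L$ transversally in a single point, lying on $K$. Its support is $K\cup D$.
- A *slide* of $K$ over another component $K'$ pushes $K$ across an embedded bigon $\Delta\subset M_{K'}$. The bigon has one side on $K$, is otherwise disjoint from $L\setminus K'$, and crosses $K'^*$ transversally at one interior point. Its support is $\Delta\setminus K'^*\subset M$.

The support of a slide is a band attached to a framing annulus of $K'$, so a slide is the usual band sum. We call blow-downs and cancellations *deletions*.

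Each move $L\to L'$ induces an isotopy class of diffeomorphisms $M_L\to M_{L'}$. For isotopies and slides this comes from isotopy extension in $M$ or $M_{K'}$. For a deletion we take the identity outside a regular neighbourhood of the support, which determines the class by (C).

**Definition 5.** The groupoid $\mathbf{Kir}(M)$ is generated by the Kirby moves, subject to the following relations. Evident small isotopies are left out of the notation.

- **(Isotopy)** Isotopies compose by concatenation, and homotopic isotopies are equal. Each move is natural under isotopies of the link together with its disc or bigon. Sliding back across the same bigon inverts a slide.

- **(Commutation)** Two slides or deletions commute if their supports are disjoint and neither changes or deletes a component over which the other slides.

- **(Pentagon)** Let $x_{12}$ slide $K_1$ over $K_2$ along a band and a thin framing annulus. Let $x_{23}$ slide $K_2$ over a third component $K_3$, with disjoint support. After $x_{12}$, the component $K_1$ has a strand parallel to $K_2$. Let $x_{13}$ slide this strand over $K_3$ across a parallel copy of the bigon of $x_{23}$. Then
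$$x_{13}\circ x_{23}\circ x_{12}=x_{12}\circ x_{23},\tag{2}$$
where on the right the framing annulus has been carried along with $K_2$.

- **(Absorption)** Let $c$ be the cancellation of $K$ and $\mu=\partial D$, and let $x$ be a slide whose support misses $D$. If $x$ slides $K$ over a third component, then $c\circ x=c$. If $x$ slides a third component over $\mu$, then $c\circ x=i\circ c$, where $i$ is the isotopy across the disc formed by $D$ and the support of $x$.

- **(Tetrahedron)** In a ball, let $U$ be the split union of unknots with framings $+1$ and $-1$. Let $H_\pm$ be the Hopf link $K\cup\mu$ with framings $\pm1$ and $0$. Fix three slides, each followed by an isotopy in the ball,
$$U\xrightarrow{\ \sigma_1\ }H_+\xrightarrow{\ \sigma_2\ }H_-\xrightarrow{\ \sigma_3\ }U. \tag{3}$$
Here $\sigma_1$ slides the $-1$-framed unknot over the other, $\sigma_2$ slides $K$ over $\mu$, and $\sigma_3$ slides $\mu$ over $K$. Let $\delta_U$ blow down both components of $U$, and let $\delta_\pm$ cancel $H_\pm$. In every ball disjoint from the rest of the link,
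$$\delta_+\sigma_1=\delta_U,\qquad \delta_-\sigma_2=\delta_+,\qquad \delta_U\sigma_3=\delta_-. \tag{4}$$

The slides (3) are the standard ones for sphere bundles over $S^2$ [9, Section 5.1]. If $e^2=1$ and $f^2=-1$ are the classes of the two handles of $U$, then the slides act by
$$(e,f)\mapsto(e,e+f)\mapsto(-f,e+f)\mapsto(-f,e). \tag{5}$$
In particular, their composite exchanges the two components of $U$.

**Lemma 6.** *Surgery defines a functor $\mathbf{Kir}(M)\to\mathbf{Man}(\partial M)$.*

*Proof.* The Isotopy relations are clear, as is Commutation when one move is a deletion. For two slides, the two sides of Commutation or Pentagon go round a square of isotopies performed in successively surgered manifolds. In the first Absorption relation, the slide is an isotopy of the support of $c$ in a surgered manifold. The Tetrahedron relations follow from (C).

For the second Absorption relation, let $V$ be a solid torus around $K\cup D$, and let $D'$ be a meridian disc of $V$ extending $D$. The annulus $D'\setminus D$ closes up in $V_{K\cup\mu}$ to a meridian disc, which meets $\mu^*$ once and misses $K^*$. We may choose the identification $V_{K\cup\mu}\cong V$ to carry this disc to $D'$. It then carries the bigon of $x$ to that of $i$. □

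**Remark 7.** Cancellation is needed as a generator for general $M$ [6, 20]. We keep it for $S^3$ as well, and do not claim that our list is minimal. The list is finite in the sense of Kirby's theorem: there are finitely many types, and a move may be supported along an entire component. For moves supported in a ball, see Martelli [18].

**Definition 8.** The category $\mathbf{Mov}$ is obtained from $\mathbf{Kir}(S^3)$ by adding the following *handle moves*:

- $h_2(K)\colon L\to L\cup K$, for a framed knot $K$ disjoint from $L$;
- $h_1(D)\colon L\to L\cup\partial D$ and $h_3(D)\colon L\cup\partial D\to L$, for a disc $D$ disjoint from $L$, with $\partial D$ given framing $0$.

Their supports are $K$ and $D$. The additional relations are as follows.

- **(Handle commutation)** Handle moves are natural under isotopies of $L$ together with the support. They commute with each other, and with Kirby moves of $L$, when the supports are disjoint.

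- **(Handle absorption)** If $x$ slides $K$ over a component of $L$, giving $K'$, then $x\circ h_2(K)=h_2(K')$. If $x$ slides a component of $L$ over $\partial D$ with support missing $D$, then $x\circ h_1(D)=h_1(D)\circ i$ and $h_3(D)\circ x=i\circ h_3(D)$, with $i$ as in Absorption.

- **(Handle cancellation)** We have $h_3(D)\circ h_2(\partial D)=\mathrm{id}$. If $K$ meets $D$ transversally in one point and $c$ is the resulting cancellation, then $c\circ h_2(K)\circ h_1(D)=\mathrm{id}$.

Send Kirby moves to mapping cylinders and $h_2(K)$ to the 2-handle along $K$. Send $h_3(D)$ to the 3-handle along the sphere obtained by capping off $D$, and $h_1(D)$ to the reverse bordism. The relations above express isotopy of attaching spheres, reordering of handles, and cancellation of handles. So we obtain a functor $\Phi\colon\mathbf{Mov}\to\mathbf{Bord}^{\mathrm{conn}}_{34}$.

## 3. The surgery space

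In this section we define the surgery space and place it in a fibre sequence. Colimits are homotopy colimits.

Let $\Sigma$ be a closed surface, possibly disconnected or empty. A *$\Sigma$-manifold* is a connected 3-manifold with boundary $\Sigma$. Let $Y_k(\Sigma)$ be the moduli space of $\Sigma$-manifolds with a framed link divided into $k$ possibly empty sublinks $L_1,\dots,L_k$.

These form a simplicial space. The face $d_0$ performs surgery on $L_1$, the face $d_k$ forgets $L_k$, and the inner faces take unions. Degeneracies insert empty sublinks. The *surgery space* is
$$\mathbb S(\Sigma)=|Y_\bullet(\Sigma)|.$$
It is connected by (LW).

Let $\mathbf{Cob}$ be the $\infty$-category of closed surfaces and 3-dimensional bordisms. Let $\mathcal C\subset\mathbf{Cob}$ consist of the bordisms all of whose components meet the incoming boundary. Gluing makes $\mathbb S$ a functor on $\mathcal C$. Galatius, Madsen, Tillmann and Weiss [7, Main Theorem and Theorem 6.1] prove that
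$$B\mathcal C\simeq B\mathbf{Cob}\simeq\Omega^{\infty-1}MTSO(3).$$
Write $G=S(O(2)\times O(2))$ for the symmetry group of a surgery tube, and $Q=\Omega^\infty\Sigma^\infty$.

**Proposition 9.** *The functor $\mathbb S$ sends every morphism of $\mathcal C$ to an equivalence, and there is a fibre sequence*
$$\mathbb S(\Sigma)\longrightarrow Q(S^1\wedge BG_+)\longrightarrow\Omega^{\infty-1}MTSO(3). \tag{6}$$
*The inclusion $Y_0(\emptyset)\to\mathbb S(\emptyset)$ is the Pontryagin–Thom map followed by the connecting map of (6).*

**3.1. Resolutions.** Write $F(A,\Sigma)\subset\mathbf{Cob}(A,\Sigma)$ for the space of connected bordisms.

**Lemma 10.** *For each closed surface $A$ there is an augmented co-semi-simplicial object $A\to A^\bullet$ in $\mathbf{Cob}$ such that*
$$\operatorname{colim}_pF(A^p,\Sigma)\simeq F(A,\Sigma)$$
*naturally in $\Sigma\in\mathcal C$. Each $A^p$ is nonempty, and is connected if $A$ is nonempty. The structure maps attach only 0- and 1-handles.*

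*Proof.* If $A$ is connected, take the constant object. If it has components $A_0,\dots,A_r$ with $r>0$, attach $p+1$ parallel 1-handles between each $A_{i-1}$ and $A_i$. Their feet lie at increasing positions $t_0<\dots<t_p$ along fixed disjoint strips in $A$. The space of such positions is contractible, so this defines $A^\bullet$. If $A$ is empty, attach $p+1$ ordered 0-handles.

By isotopy extension, the fibre of $F(A^p,\Sigma)\to F(A,\Sigma)$ over $X$ is the space of embeddings of these handles in $X$. Their complement is automatically connected. By shrinking the handles, we may replace disjointness by disjointness of their cores, which are arcs or points.

The fibres then form a nonempty topological flag complex. Given finitely many vertices, general position provides a vertex with disjoint cores and, in the case of arcs, later position. Such a flag complex is weakly contractible [8, Theorem 6.2]. □

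Let $\mathbb A=\coprod_nB(G\wr\mathfrak S_n)$ be the commutative monoid of finite families of tubes. Remembering only the tubes gives a simplicial map from $Y_\bullet(\Sigma)$ to the bar construction $\mathbb A^\bullet$. The fibre over a point of $\mathbb A^k$ is $F(A,\Sigma)$, where $A$ is the union of the boundary tori.

Applying the mirror image of Lemma 10 to these fibres gives a semi-simplicial object $\Sigma_\bullet\to\Sigma$ in $\mathcal C$ with
$$\operatorname{colim}_p\mathbb S(\Sigma_p)\simeq\mathbb S(\Sigma). \tag{7}$$

**3.2. Invertibility of gluing.** Suppose that two morphisms of $\mathcal C$ differ by surgery on a link $J$. Inserting $J$ at each possible level gives a simplicial homotopy between the induced maps on $Y_\bullet$. By (LW), any two connected bordisms with the same ends therefore induce homotopic maps on $\mathbb S$.

It follows that $\mathbb S$ inverts any connected bordism between connected surfaces. Indeed, both composites with the reverse bordism induce the same map as a cylinder.

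Now let $\Sigma$ be nonempty. The diagram in (7) consists of equivalences, and its indexing category is contractible. So $\mathbb S$ inverts the connected bordism $V\colon\Sigma_0\to\Sigma$. Any connected bordism from a connected surface to $\Sigma$ induces the same map as one factoring through $V$, so it is also inverted. For any $W\colon\Sigma\to\Sigma'$ in $\mathcal C$ with $\Sigma'$ nonempty, both $V$ and $W\circ V$ are inverted, and hence so is $W$.

Finally, (7) for the empty surface now shows that the ball $S^2\to\emptyset$ is inverted. The same argument then handles $\Sigma'=\emptyset$.

**3.3. Proof of Proposition 9.** If $A$ is connected, then $F(A,-)=\mathcal C(A,-)$, so its colimit over $\mathcal C$ is contractible. Lemma 10 extends this conclusion first to nonempty $A$ and then to empty $A$. Thus $\operatorname{colim}_{\mathcal C}Y_k\simeq\mathbb A^k$, and
$$\operatorname{colim}_{\mathcal C}\mathbb S\simeq B\mathbb A\simeq Q(S^1\wedge BG_+)$$
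by the Barratt–Priddy–Quillen–Segal theorem [21]. Since $\mathbb S$ inverts all morphisms, the map from this colimit to $B\mathcal C$ has fibre $\mathbb S(\Sigma)$. This gives (6).

The map $Y_0\to\mathbb S$ is natural on $\mathcal C$, and $Y_0$ has contractible colimit. So $Y_0(\emptyset)\to\mathbb S(\emptyset)$ factors through the connecting map. The inclusion $Y_0\subset\mathbf{Cob}(\emptyset,-)$ identifies the first factor with the standard map $Y_0(\emptyset)\to\Omega B\mathbf{Cob}$, which is the Pontryagin–Thom map. □

## 4. Loops and spheres of surgeries

In this section we fix $\Sigma$, write $\mathbb S=\mathbb S(\Sigma)$, and find generators for $\pi_1\mathbb S$ and $\pi_2\mathbb S$.

**4.1. The 2-category of surgeries.** A *surgery* from $M$ to $N$ is a framed link $L\subset M$ together with a diffeomorphism $M_L\to N$. Let $E(M,N)$ be the space of these. A *string* is a sequence $(e_1,\dots,e_k)$ of surgeries $e_i\in E(M_{i-1},M_i)$, with links $L_i$.

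Using (1), we can trace a point of $L_i$ backwards through the earlier manifolds. A *connection* is a point of $L_i$ which lands on a dual link $L_j^*$ with $j<i$. It goes *from* a component of $L_i$ *to* a component of $L_j$.

A string is *generic* if it has no connections. All its links then trace back to $M_0$, and their union defines a single surgery, the *merger* of the string.

**Definition 11.** The 2-category $\mathcal S$ has $\Sigma$-manifolds as objects and strings as 1-morphisms. Its 2-morphisms are generated by the following invertible cells:

- paths in the spaces $E(M,N)$;
- a cell from each generic pair to its merger;
- a unit cell from each identity surgery to the empty string.

Paths compose as in the fundamental groupoid. Merger cells are natural along paths of generic pairs, associative on generic triples, and unital.

The $k$-simplices of $Y_\bullet$ with prescribed vertices are exactly the generic strings of length $k$. Prescribing the vertices from a discrete set of manifolds, containing every diffeomorphism type, does not change the realization: over each simplex of $Y_\bullet$ one obtains a join of nonempty codiscrete simplicial spaces, which is contractible.

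Definition 11 lists the cells of dimension at most 3 in this model of $\mathbb S$. Hence the fundamental 2-groupoid of $\mathbb S$ is obtained from $\mathcal S$ by inverting the 1-morphisms.

A slide over $K'$ lifts to $\mathcal S$. We split off the surgery on $K'$ by an inverse merger cell, follow the path given by the bigon, and merge again.

**4.2. Four spheres.** We fix three *patterns* $(V,J)$: a ball containing a $+1$-framed unknot, a ball containing a $-1$-framed unknot, and a solid torus containing its core $K$ and a 0-framed meridian $\mu$. Fix identifications $V_J\cong V$, the last as in the proof of Lemma 6. An embedding $v$ of a pattern in $M$ then gives a surgery $j_v\in E(M,M)$.

Choose a base manifold $M_0$ and a ball $B\subset M_0$. Let $v_+$ and $v_-$ be disjoint embeddings of the ball patterns in $B$. Put $b_\pm=j_{v_\pm}$, and let $u$ be the merger of $(b_+,b_-)$. Let $w_\pm$ be embeddings of the solid torus pattern in $B$ giving $H_\pm$.

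We define four automorphisms of 1-morphisms of $\mathcal S$, all supported in $B$:

- $f_\pm$ rotates the unknot of $b_\pm$ through the angle $\pi$ about a diameter;
- $s$ exchanges two disjoint copies of the positive ball pattern;
- $\theta=\sigma_3\sigma_2\sigma_1$ is a lift of (3) to $u\Rightarrow j_{w_+}\Rightarrow j_{w_-}\Rightarrow u$.

Where necessary we use (C) to isotope the identification of the surgered manifold back to the prescribed one. Whiskering by an inverse 1-morphism turns each of these automorphisms into an element of $\pi_2\mathbb S$.

**Proposition 12.** *The group $\pi_1\mathbb S$ is free abelian on $b_+$ and $b_-$. The group $\pi_2\mathbb S$ is isomorphic to $(\mathbb Z/2)^4$, with basis $f_+,f_-,s,\theta$.*

All these elements come from $\mathbb S(S^2)$ by gluing. By Proposition 9 we may therefore assume $\Sigma=\emptyset$ and $M_0=S^3$.

**4.3. Upper bounds.** We use the groups computed in Appendix A.

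**Lemma 13.** *The group $\pi_1\mathbb S$ is an extension of $\mathbb Z$ by $\mathbb Z$, and $\pi_2\mathbb S$ has order at most $16$.*

*Proof.* Since $G$ has two components, $\pi_1^s(BG_+)\cong(\mathbb Z/2)^2$. By Lemma 17, the sequence (6) gives
$$\pi_2MTSO(3)\to\pi_2\mathbb S\to(\mathbb Z/2)^2\to\mathbb Z\to\pi_1\mathbb S\to\mathbb Z\to0.$$
This proves the first claim. Let $\xi\in\pi_2MTSO(3)$ be the class of the nontrivial linear $S^3$-bundle over $S^2$. The quotient $\pi_2MTSO(3)/\langle\xi\rangle$ has order at most 4, so it remains to show that $\xi$ dies in $\pi_2\mathbb S$.

A circle action on a closed connected 3-manifold gives a map $S^2\subset BS^1\to Y_0\to\mathbb S$, and an equivariant surgery gives a homotopy of such maps. Write $S^3(a,b)$ for the linear action with weights $a,b$. By Proposition 9, the image of $\xi$ is represented by $S^3(0,1)$.

Surgery on a coordinate circle turns $S^3(a,b)$ into $S^2(a)\times S^1(b)$. The map $(x,t)\mapsto(t^{-1}x,t)$ is an equivariant diffeomorphism
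$$S^2(1)\times S^1(1)\cong S^2(0)\times S^1(1).$$
So $S^3(0,1)$ and $S^3(1,1)$ give homotopic maps to $\mathbb S$. The second is null-homotopic, because the loop with weights $(1,1)$ is trivial in $\pi_1SO(4)$. □

**4.4. Proof of Proposition 12.** Taking traces of surgeries maps $\mathcal S$ to the 2-category of closed 3-manifolds, 4-dimensional bordisms, and isotopy classes of diffeomorphisms. By [7] we obtain homomorphisms
$$\pi_1\mathbb S\to\pi_0MTSO(4),\qquad \pi_2\mathbb S\to\pi_1MTSO(4).$$

The first sends $b_\pm$ to $[\pm\mathbb{CP}^2]-[S^4]$, with Euler characteristic and signature $(1,\pm1)$. These form a basis, by Lemma 17. A surjection from an extension of $\mathbb Z$ by $\mathbb Z$ onto $\mathbb Z^2$ is an isomorphism, which proves the first claim.

Each of $f_+,f_-,s,\theta$ determines a bundle over $S^1$, whose fibre $X$ is the trace closed up with two balls. Let $g$ be the monodromy on $H_2(X)$. The image in $\pi_1MTSO(4)$ is the Pontryagin–Thom class of this bundle minus that of the trivial bundle. We evaluate four homomorphisms $\pi_2\mathbb S\to\mathbb Z/2$.

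- Let $p$ be induced by the map $\mathbb S\to Q(S^1\wedge BG_+)\to Q(S^1)$. It is the sign of the permutation of the link components.

- The symbols of the real elliptic operators $d^*+d^\pm$ on 1-forms define classes in $KO^0(MTSO(4))$. These give homomorphisms $\varepsilon_\pm$ to $\pi_1KO=\mathbb Z/2$. The fibres $X$ are simply connected, so by the families index theorem [1], $\varepsilon_\pm$ is $w_1$ of the bundle of self-dual or anti-self-dual harmonic 2-forms.

- Let $w$ be the characteristic number $w_2w_3$ of the total space. By [16] it is the difference of the mod 2 and rational semicharacteristics. Thus
$$w=\dim\operatorname{coker}(g-1;\mathbb F_2)-\dim\operatorname{coker}(g-1;\mathbb Q)\pmod 2.$$

For $f_\pm$ we have $X=\pm\mathbb{CP}^2$ and $g=-1$. For $s$, the map $g$ exchanges the two generators of $H_2(\mathbb{CP}^2\#\mathbb{CP}^2)$. For $\theta$ it is an automorphism of the form $\langle1\rangle\oplus\langle-1\rangle$, so it is $\operatorname{diag}((-1)^a,(-1)^b)$ for some $a,b$. By (5), $\theta$ exchanges the components. The values are therefore:

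| | $p$ | $\varepsilon_+$ | $\varepsilon_-$ | $w$ |
|---|---|---|---|---|
| $f_+$ | 0 | 1 | 0 | 1 |
| $f_-$ | 0 | 0 | 1 | 1 |
| $s$ | 1 | 1 | 0 | 0 |
| $\theta$ | 1 | $a$ | $b$ | $a+b$ |

Adding $af_++bf_-$ to the last row gives $(1,0,0,0)$, so the rows are independent. Together with Lemma 13, this proves the proposition. □

## 5. Coherence

In this section we add the deletions to $\mathcal S$ and prove that the result is trivial.

**Definition 14.** The 2-category $\mathcal K$ is obtained from $\mathcal S$ by adding an invertible cell $\omega_v\colon j_v\Rightarrow\mathrm{id}$ for each embedding $v$ of a pattern. The additional relations are as follows.

- **(Naturality)** The cells $\omega_v$ are natural along paths of embeddings.
- **(Locality)** Let $e$ be a surgery whose link misses $v$, so that $e$ carries $v$ to an embedding $v'$. The pairs $(j_v,e)$ and $(e,j_{v'})$ have the same merger. The two 2-morphisms from this merger to $e$, given by $\omega_v$ and $\omega_{v'}$, agree.
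- **(Flip)** $\omega_{v_\pm}\circ f_\pm=\omega_{v_\pm}$.
- **(Tetrahedron)** The equations (4) hold in $B$, where $\delta_\pm=\omega_{w_\pm}$ and $\delta_U$ is given by $\omega_{v_+}$ and $\omega_{v_-}$.

**Proposition 15.** *Between any two parallel 1-morphisms of $\mathcal K$ there is exactly one 2-morphism.*

*Proof.* We first show that all 1-morphisms are equivalences. Every surgery is isomorphic to a string of diffeomorphisms and surgeries on knots, and diffeomorphisms are invertible.

Let $e$ be surgery on a knot $K$, and let $\bar e$ be the dual surgery on $K^*$. Push the link of $\bar e$ off $K^*$. The pair becomes generic, and its merger is surgery on $K$ and a 0-framed meridian, with identification supported in a tube. By (C) this merger is isomorphic to some $j_v$, and hence to the identity. By symmetry, $e$ is an equivalence.

Attach to $\mathbb S$ a 2-cell for each $\omega_v$ and a 3-cell for each relation of Definition 14. Call the result $\mathbb K$. Since the 1-morphisms of $\mathcal K$ are already equivalences, $\mathcal K$ is equivalent to the fundamental 2-groupoid of $\mathbb K$. We must show that $\pi_1\mathbb K=\pi_2\mathbb K=0$.

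Let $\mathbb S^+$ be the union of $\mathbb S$ with the two cells $\omega_{v_\pm}$. Let $v$ and $v'$ be any two embeddings of the same pattern. Their exteriors are connected and have the same boundary, so by (LW) some surgery disjoint from $v$ carries it to $v'$. We may therefore build $\mathbb K$ from $\mathbb S^+$ in four stages:

1. Attach each remaining $\omega_v$ for a ball pattern, with one Locality cell relating it to $\omega_{v_+}$ or $\omega_{v_-}$.
2. Attach $\omega_{w_+}$, with the cell $\delta_+\sigma_1=\delta_U$.
3. Attach each remaining $\omega_v$ for the solid torus pattern, with one Locality cell relating it to $\omega_{w_+}$.
4. Attach all remaining 3-cells.

In the first three stages, each new 2-cell occurs exactly once in the boundary of its 3-cell, so the homotopy type is unchanged. Hence $\mathbb S^+\to\mathbb K$ is surjective on $\pi_1$ and $\pi_2$.

By Proposition 12, the space $\mathbb S^+$ is simply connected and
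$$\pi_2\mathbb S^+\cong H_2(\mathbb S^+)\cong H_2(\mathbb S).$$
Hopf's sequence $\pi_2\mathbb S\to H_2(\mathbb S)\to H_2(\mathbb Z^2)\to0$ shows that this group is generated by $f_+,f_-,s,\theta$ and one torus. For the torus we take the isomorphism $(b_+,b_-)\cong u\cong(b_-,b_+)$ given by merger cells.

By Locality, the 2-morphism deleting two disjoint patterns does not depend on their order. This says that the sphere obtained by capping off the torus with the cells $\omega_{v_\pm}$ dies in $\mathbb K$. Together with Naturality, it also gives $\delta\circ s=\delta$, where $\delta$ deletes the two exchanged patterns. So $s$ dies. The Flip relations kill $f_\pm$. Finally, the Tetrahedron relations give $\delta_U\circ\theta=\delta_U$, which kills $\theta$. □

## 6. From surgeries to framed links

In this section we read 2-morphisms of $\mathcal K$ as sequences of Kirby moves. A generic string $x$ from $M$ to $N$ has a merger, which we write as $(L_x,\varphi_x)$.

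**Proposition 16.** *There is a functor $R$ from the full subgroupoid of generic strings in $\mathcal K(M,N)$ to $\mathbf{Kir}(M)$, with $R(x)=L_x$. For $\alpha\colon x\Rightarrow y$, the morphism $R(\alpha)$ induces $\varphi_y^{-1}\varphi_x$ up to isotopy. Every Kirby move starting at $L_x$, and every inverse of one, is the image of a 2-morphism starting at $x$.*

The groupoid $\mathcal K(M,N)$ is generated by the whiskered generators of $\mathcal K$, subject to the whiskered relations and the interchange laws. We treat these in turn. Every string is joined by a path to a generic string, and we use such paths to extend $R$ to all objects.

**6.1. Paths.** Fix the intermediate manifolds, and let $P=\prod_iE(M_{i-1},M_i)$. The path generators, with their relations and interchange laws, present the fundamental groupoid of $P$.

Composing $e_i$ with a small isotopy of $M_{i-1}$ moves $L_i$ arbitrarily relative to the earlier data. For curves in a 3-manifold, intersection has codimension 1 and tangency has codimension 3. By (1), a limit of connections is a chain of connections. Transversality therefore gives the following.

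- A path in general position meets finitely many nongeneric strings. Each has one connection and is crossed transversally. We call these strings *walls*.
- A homotopy in general position contains arcs of walls, and finitely many strings with two connections, occurring independently.

Away from the walls, a path gives an isotopy of $L_x$. Suppose a wall has a connection from $K$ to $K'$. Near the wall, $K'$ traces back to $M$, and the other components trace back to $M_{K'}$, where $K$ crosses $K'^*$ once. We assign to this crossing the slide across a small bigon. The Isotopy relations show that the result is independent of the small bigon, is natural along the wall, and is inverted on crossing back.

It remains to go round a string with two connections. If neither connection starts on the component where the other ends, we obtain two slides with disjoint supports, and Commutation applies.

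Otherwise the connections go from $K_1$ to $K_2$ and from $K_2$ to $K_3$. Choose parameters $(s,t)$ in which the two walls are $s=0$ and $t=0$. Near the first connection, $K_1$ projects to the normal disc of $K_2^*$ as the line $\{(x,s)\}$, to first order. Its coordinate along $K_2^*$ is close to some $w_0$.

By (1), this arc traces back to a curve following one half of $K_2$, and the two signs of $s$ give complementary halves. Generically the second connection starts at a point $z_0$ interior to one half. The traced curve passes $z_0$ at a small distance $r>0$ from $K_2$, in the direction $w_0$, when $s$ is approximately $r\,\mathrm{Im}\,z_0$. For each such $r$ it meets $K_3^*$ at a unique small value of $t$.

So exactly one further wall, from $K_1$ to $K_3$, ends at the origin. It lies on the side where the strand of $K_1$ follows $K_2$ past $z_0$, and its bigon is parallel to that of the slide of $K_2$. The loop round the origin therefore reads (2), up to commuting $x_{13}$ with $x_{23}$. This defines $R$ on the fundamental groupoid of $P$.

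**6.2. Mergers and units.** The whiskered instances of a merger cell are indexed by the open subset of $P$ where one adjacent pair is generic. Merging that pair changes neither the connections nor the link traced back to $M$. Thus a path in general position gives the same moves before and after merging.

We send the merger cell at a generic string to the identity. This is natural along paths, so it extends uniquely to all strings in the open subset. Unit cells are treated in the same way.

**6.3. Deletions.** The whiskered instances of $\omega_v$ are indexed by the space of strings with an embedding $v$ of a pattern in one of the manifolds $M_i$. We need a natural isomorphism between two functors on its fundamental groupoid, obtained by inserting and by omitting $j_v$.

Shrink the pattern towards its core, which is a point or a circle. Suppose the string is generic, and the pattern misses both the earlier dual links and the later links, all traced to $M_i$. Then the pattern traces back to $M$, and we send $\omega_v$ to the corresponding deletion.

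We check naturality along a path in general position. Away from walls it follows from the Isotopy relations. There are three kinds of wall.

1. A connection occurs which does not involve the core. The slide and the deletion have disjoint supports, and Commutation applies.

2. The core crosses an earlier dual knot. It must be a circle, since a point misses curves in a generic path. We may keep $\mu$ away from the crossing. Then only $K$ crosses the dual knot, and we obtain the first Absorption relation.

3. A later link crosses the core, which is again a circle. Move $\mu$ along the core to the crossing point. Arrange that the moving strand sweeps across the meridian disc of the tube containing $\mu$. By our choice of identification for this pattern, the traced strand crosses $\mu^*$ once and misses $K^*$. We obtain the second Absorption relation.

This defines $R$ on all whiskered generators. It respects their naturality relations and their interchange laws with paths.

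**6.4. The remaining relations.** By the naturality just established, each remaining relation may be checked after moving its whiskering strings and patterns into general position. For Flip and Tetrahedron, we also move the whiskering strings so that their traced links and dual links miss the ball $B$.

Merger and unit cells then become identities. So their associativity, unit, and interchange laws hold. The two sides of Locality become the same deletion. Interchange of two cells $\omega_v$ becomes Commutation. Flip follows from the Isotopy relations, because the rotation returns the unoriented disc to itself. The Tetrahedron relations become (4).

Thus $R$ is a functor. It induces the stated diffeomorphisms, by the definition of the diffeomorphism attached to each move.

To lift a move starting at $L_x$, first merge $x$ to a single surgery. Isotopies lift to paths, and slides lift as in Section 4.1. For a deletion, split off the corresponding $j_v$ and apply $\omega_v$. Inverse moves lift by reversing these steps. This proves Proposition 16. □

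**6.5. Proof of Theorem 1.** Essential surjectivity is (LW).

Let $g\colon M_L\to M_{L'}$ be a diffeomorphism. By Proposition 15 there is a 2-morphism $(L,g)\Rightarrow(L',\mathrm{id})$. Its image under $R$ is a sequence of Kirby moves inducing $g$, so the functor is full.

Let $m\colon L\to L$ be a sequence of Kirby moves whose diffeomorphism is isotopic to the identity. By Proposition 16 it lifts to a 2-morphism $(L,\mathrm{id})\Rightarrow(L,\varphi)$, with $\varphi$ isotopic to the identity. Such an isotopy is a path in $E(M,M_L)$ with constant link, which $R$ sends to the identity.

Composing with this path gives an automorphism $\alpha$ of $(L,\mathrm{id})$ with $R(\alpha)=m$. By Proposition 15 we have $\alpha=\mathrm{id}$, so $m=\mathrm{id}$. Hence the functor is faithful. □

## 7. From bordisms to movies

In this section we construct an inverse $\Psi$ to the functor $\Phi$ of Section 2.

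Juhász [12, Theorem 1.7] proves that $\mathbf{Bord}^{\mathrm{conn}}_{34}$ is generated by diffeomorphisms and by surgeries $e_{M,S}$ on framed 0-spheres, 1-spheres, and nonseparating 2-spheres. His relations are as follows:

- (J1) diffeomorphisms compose, and isotopic diffeomorphisms agree;
- (J2) surgery is natural under diffeomorphisms;
- (J3) surgeries on disjoint spheres commute;
- (J4) two surgeries cancel if the second attaching sphere meets the first belt sphere transversally in one point;
- (J5) reflecting both factors in the parametrization of $S$ does not change $e_{M,S}$.

**7.1. Defining the functor.** By Theorem 1, we may define $\Psi$ on manifolds and diffeomorphisms as an inverse to surgery. This gives (J1).

Fix a round disc $D_0\subset S^3$, with 0-framed boundary $K_0$. The moves $h_1(D_0)$, $h_2(K_0)$, $h_3(D_0)$, with no other link present, are standard models for the three kinds of surgery. Let $C_1,C_2,C_3$ be the exteriors of their attaching spheres. Thus $C_2$ is the exterior of $K_0$. Each of $C_1$ and $C_3$ is a copy of $S^2\times I$, in which $K_0^*$ leaves an arc $a$ whose exterior is the exterior of $D_0$.

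Suppose $e_{M,S}$ attaches a $k$-handle. The exterior of $S$ is connected and has the same boundary as $C_k$, so it is obtained by surgery on a link $L\subset C_k$. We may assume that $L$ misses $a$ when $k\ne2$. This gives a standard handle move in the presence of $L$, together with identifications of its source and target with $M$ and $M(S)$. We define $\Psi(e_{M,S})$ to be this move, composed with the Kirby moves corresponding to those identifications.

By Theorem 1 for $C_k$, any two choices differ by Kirby moves in $C_k$ which respect the identifications. Shrink the supports and use general position. These moves become composites of moves missing $K_0$ or $D_0$, and of isotopies crossing $a$.

The first kind commute with the handle move by Handle commutation. A crossing of $a$ is a slide over $K_0$ at one end of the handle move, and an isotopy across $D_0$ at the other. It commutes with the handle move by Handle absorption. By the faithfulness in Theorem 1, the Kirby moves at each end are determined by the diffeomorphisms they induce. Hence $\Psi(e_{M,S})$ is well defined.

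**7.2. Proof of the relations.**

*J2.* This is immediate from the definition.

*J3.* All four manifolds in the square are connected, so the exterior of the two spheres is connected. By (LW) it is obtained by surgery from the exterior of two standard models with disjoint supports. Use this diagram for all four edges and apply Handle commutation.

*J4.* For a 1-handle and a 2-handle, the two feet and the arc joining them have a ball neighbourhood in $M$. For a 2-handle and a 3-handle, the attaching circle bounds a disc inducing its framing, and this disc has a ball neighbourhood. By (LW), choose a diagram whose link misses the ball. Within the ball we have one of the Handle cancellation relations. The resulting diffeomorphism is the required one, by (C).

*J5.* Choose the standard models to be symmetric under the half-turn about a diameter of $D_0$. This half-turn induces the reflection of the parametrization. It is the end of an isotopy of $S^3$ returning $D_0$ to itself, so Handle commutation gives (J5).

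**7.3. Proof of Theorem 2.** By construction $\Phi\Psi\cong\mathrm{id}$, so $\Psi$ is faithful. It is essentially surjective by Theorem 1.

To prove that it is full, we show that every handle move becomes a standard one after composing with Kirby moves. Any disc can be isotoped to $D_0$, which deals with $h_1$ and $h_3$.

For $h_2(K)$, introduce split $\pm1$-framed unknots, using Handle commutation. Then slide strands of $K$ over them, using Handle absorption. These slides can change any crossing of $K$ and adjust its framing. So we can make $K$ a 0-framed unknot and isotope it to $K_0$.

Thus $\Psi$ is an equivalence, and so is $\Phi$. □

Corollary 3 follows. For its second statement, removing two balls identifies closed connected oriented 4-manifolds with the endomorphisms of $S^3$.

## Appendix A. Low-degree homotopy of Madsen–Tillmann spectra

We use the exact sequence
$$\pi_kMTSO(d)\to\pi_k^s(BSO(d)_+)\to\pi_kMTSO(d-1)\to\pi_{k-1}MTSO(d) \tag{8}$$
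from [7, Section 3]; see also [5]. On $\pi_0$ the first map is the Euler characteristic. The second map is the Pontryagin–Thom map of the universal $S^{d-1}$-bundle. Moreover $\pi_{-1}MTSO(d+1)=\Omega_d^{SO}$, which is $0$, $\mathbb Z$, $\mathbb Z/2$ for $d=3,4,5$.

**Lemma 17.** *We have $\pi_0MTSO(3)=0$ and $\pi_1MTSO(3)\cong\mathbb Z$. The group $\pi_2MTSO(3)/\langle\xi\rangle$ has order at most $4$. The Euler characteristic and signature identify $\pi_0MTSO(4)$ with the lattice of pairs of integers of equal parity.*

*Proof.* By (8), $\pi_0MTSO(d)$ is an extension of $\Omega^{SO}_d$ by the cyclic group generated by $[S^d]$. This generator is annihilated by the Euler characteristic of any closed oriented $(d+1)$-manifold. Using $S^4$, $\mathbb{CP}^2$ and $S^6$, we obtain the two statements about $\pi_0$, and also $|\pi_0MTSO(5)|\le4$.

The group $\pi_1^s(BSO(d)_+)\cong\mathbb Z/2$ is generated by $\eta$. Since $[S^3]=0$, the group $\pi_1MTSO(3)$ is the kernel of the Euler characteristic on $\pi_0MTSO(4)$. This kernel is $\mathbb Z$.

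Taking $d=5$ in (8) gives $|\pi_1MTSO(4)|\le8$. The map $\pi_1MTSO(4)\to\pi_1^s(BSO(4)_+)$ sends $\eta[\mathbb{CP}^2]$ to $\eta$, so its kernel has order at most 4. By (8), this kernel is the cokernel of
$$\pi_2^s(BSO(4)_+)\to\pi_2MTSO(3).$$
The source is generated by $\eta^2$ and $\pi_2BSO(4)$. The first maps to $\eta^2[S^3]=0$, and the generator of the second maps to $\xi$. □
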